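\documentclass{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\dn}{\partial_{\mathbf n}}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{A Remez inequality for the wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove interior and boundary observation estimates for waves from measurable sets. They hold in the optimal time and have the optimal dependence on the frequency of the wave and on the measure of the set.
\end{abstract}
\maketitle

\section{Introduction}\label{S:1}

A wave can be almost invisible from a region that its rays avoid. Quantitative unique continuation asks how small it can be there and for how long one has to observe it. By duality, the answer gives the time and the cost of approximate control.

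Let $M$ be a smooth, compact and connected Riemannian manifold of dimension $n\ge 2$, with or without boundary. We consider the nonzero real solutions of
\begin{equation}\label{E:wave}
\begin{cases}
\partial_t^2u-\triangle u=0,\ &\text{in}\ M\times\R,\\
u=0,\ &\text{on}\ \partial M\times\R,\\
(u,\partial_tu)(0)=(u_0,u_1)\in H^1_0\times L^2,
\end{cases}
\end{equation}
and we set
\begin{equation*}
N(u)=\|(u_0,u_1)\|_{H^1\times L^2},\quad N_-(u)=\|(u_0,u_1)\|_{L^2\times H^{-1}},\quad \Lambda(u)=\frac{N(u)}{N_-(u)}.
\end{equation*}
The number $\Lambda(u)\ge 1$ is the typical frequency of $u$. No bound on the spectrum of $u$ is assumed. We write $d$ for the distance in $M$ and $B(x,r)$ for its open balls.

When $\omega\subset M$ is open and $T>2\max_xd(x,\omega)$, Tataru's theorem \cite{T} shows that $u$ cannot vanish on $\omega\times(0,T)$. Logarithmic stability estimates were obtained in \cite{R} for large times and in \cite{BKL} with a nearly optimal power of the logarithm. Laurent and L\'eautaud \cite[Theorem 1.1]{LL} proved the optimal one: for such $\omega$ and $T$ there are $C$, $\kappa$ and $\mu_0$ with
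\begin{equation}\label{E:LL}
N_-(u)\le Ce^{\kappa\mu}\|u\|_{L^2(0,T;H^1(\omega))}+C\mu^{-1}N(u),\quad\text{when}\ \mu\ge\mu_0.
\end{equation}
Thus a wave is at least of size $e^{-C\Lambda(u)}N(u)$ on $\omega\times(0,T)$. They prove the same for open subsets of $\partial M$.

For the heat equation, open sets can be replaced by measurable sets \cite{AE}, and even by some sets of measure zero \cite{BM1}. For eigenfunctions, the order of vanishing is at most a constant times the frequency \cite{DF}, and there is a Remez inequality on measurable sets \cite{LM}. Less is known for waves; see the discussion in \cite[\S 1.5]{BPP}. Burq and Moyano \cite{BM2} proved logarithmic decay, as $t\to\infty$, with a damping that is positive on a measurable set. Lebeau \cite{L} proved strong uniqueness from a time segment, and Vessella \cite{V} quantified it with a non-optimal power of the logarithm. The qualitative uniqueness from a set of positive measure can be deduced from \cite{L} and \cite{T} by means of density points, and we do not claim it as new.

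These works leave open whether \eqref{E:LL} holds for measurable sets, in the same time and with the same rate, and how it depends on the size of the set. We answer both questions.

We first explain what it means to observe at a point. For $\psi$ in the Schwartz class, the function $u_\psi=\int\psi(s)u(\cdot,s)\,ds$ is smooth on $M$; see \eqref{E:smooth}. For every $x\in M$ and every open interval $I$ we define
\begin{equation*}
\|u(x,\cdot)\|_{L^2(I)}=\sup\{|u_\psi(x)|:\psi\in C_0^\infty(I),\ \|\psi\|_{L^2}\le 1\}\in[0,\infty].
\end{equation*}
This is lower semicontinuous in $x$ and has its usual value for almost every $x$. The same definition applies to the normal derivative $\dn u$ on $\partial M$. We observe with Borel measures $\nu$ such that
\begin{equation}\label{E:nu}
\nu(B(x,\rho))\le\rho^s\quad\text{and}\quad\nu(B(x,\ell))\ge m,\quad\text{for all}\ x\in M,\ \rho>0.
\end{equation}

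\begin{theorem}\label{T:1}
Let $0<2\ell<T$. There is $C=C(M,\ell,T)$ such that
\begin{equation}\label{E:main}
\|u\|_{L^2(E\times(0,T))}\ge m^{C\Lambda(u)}N(u)
\end{equation}
for all $u$, all $0<m\le\frac12$ and all measurable sets $E\subset M$ with $|E\cap B(x,\ell)|\ge m$ for every $x\in M$. More generally, if $\nu$ satisfies \eqref{E:nu} with $s>n-1$, then
\begin{equation}\label{E:mainnu}
\int_M\|u(x,\cdot)\|_{L^2(0,T)}\,d\nu\ge m^{C\Lambda(u)}N(u),\quad\text{with}\ C=C(M,\ell,T,s).
\end{equation}
\end{theorem}

The corresponding result at the boundary is the following.

\begin{theorem}\label{T:2}
Let $\partial M\ne\emptyset$ and $0<2\ell<T$. There is $C=C(M,\ell,T)$ such that
\begin{equation*}
\|\dn u\|_{L^2(\Gamma\times(0,T))}\ge m^{C\Lambda(u)}N(u)
\end{equation*}
for all $u$, all $0<m\le\frac12$ and all measurable sets $\Gamma\subset\partial M$ such that $\Gamma\cap B(x,\ell)$ has surface measure at least $m$ for every $x\in M$. More generally, there is $\gamma=\gamma(n)>0$ such that \eqref{E:mainnu} holds for $\dn u$, whenever $\nu$ is carried by $\partial M$ and satisfies \eqref{E:nu} with $s>n-1-\gamma$.
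\end{theorem}

When $T>2\operatorname{diam}M$, the hypothesis on $E$ is just $|E|\ge m$. For a given set $E$ of positive measure, let $E_*$ be the support of $\chi_E\,dx$. If $\ell>\max_xd(x,E_*)$, then $|E\cap B(x,\ell)|$ is positive and lower semicontinuous in $x$, so it has a positive minimum. Hence \eqref{E:main} applies as soon as
\begin{equation*}
T>2\max_xd(x,E_*),
\end{equation*}
which is the same time as for open sets. By Frostman's lemma, \eqref{E:mainnu} applies to every compact set of Hausdorff dimension larger than $n-1$, when $T>2\operatorname{diam}M$.

Both theorems rest on a bound for the order of vanishing of a wave along time segments, which extends the one in \cite{DF}. We call a solution \emph{smooth} when its data lie in the domain of every power of the Dirichlet Laplacian. We say that $X\subset M$ is \emph{$\ell$-dense} when $d(x,X)\le\ell$ for all $x\in M$, and we write $X_r=\bigcup_{x\in X}B(x,r)$.

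\begin{theorem}\label{T:3}
Let $I\subset[0,T]$ be a closed interval of length larger than $2\ell$. There is $K=K(M,\ell,T,I)$ such that
\begin{equation*}
\sup_{X_r\times I}|u|\ge r^{K\Lambda(u)}N(u)
\end{equation*}
for all smooth solutions $u$, all $\ell$-dense sets $X$ and all $0<r\le\frac12$.
\end{theorem}

To our knowledge, an exponent which is linear in $\Lambda(u)$ and uniform as $r\to 0$ is new, even when $X$ is a single point.

The passage from waves to harmonic functions through a Gaussian transform in time is used in \cite{R} and \cite{L}. The propagation of smallness from $E\times(\text{interval})$ for a harmonic extension, together with Chebyshev's inequality, is the technique of \cite{AE} and \cite{BM1}. We use \eqref{E:LL} as a known result. The difficulty is that the Gaussian parameter must grow with $\log(1/r)$, and then the harmonic extension is too large on balls of fixed size. We avoid this loss by an induction from radius $r$ to radius $r^2$, in which the exponent is multiplied by the factors of a convergent product.

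Section \ref{S:2} deduces Theorems \ref{T:1} and \ref{T:2} from Theorem \ref{T:3}. The cost of approximate control is given in Remark \ref{R:1}, and the optimality of the results in Remark \ref{R:2}. Theorem \ref{T:3} is proved in Section \ref{S:3}.

\section{Proof of Theorems \ref{T:1} and \ref{T:2}}\label{S:2}

Let $\{e_j\}$ be an orthonormal basis of real Dirichlet eigenfunctions, with $-\triangle e_j=\lambda_j^2e_j$, and write $u(t)=\sum c_j(t)e_j$. Setting $w_j=c_j(0)^2+c_j'(0)^2/(1+\lambda_j^2)$, we have
\begin{equation*}
N_-(u)^2=\sum w_j,\qquad N(u)^2=\sum(1+\lambda_j^2)w_j.
\end{equation*}
Also, $\|u(s)\|_{L^2}\le C(1+|s|)N(u)$ and $\triangle^iu_\psi=u_{\psi^{(2i)}}$. Elliptic regularity and Sobolev's embedding show that $u_\psi$ is smooth and that, for some $k_0=k_0(n)$,
\begin{equation}\label{E:smooth}
\|u_\psi\|_{C^1(M)}\le CN(u)\sum_{i\le k_0}\int(1+|s|)|\psi^{(i)}(s)|\,ds.
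\end{equation}

For $\mu\ge 1$, let $G(z)=(\mu/2\pi)^{1/2}e^{-\mu z^2/2}$ and define, for $(x,y)\in M\times\R$,
\begin{equation*}
W_t(x,y)=\int\operatorname{Re}G(t+iy-s)\,u(x,s)\,ds=\sum_je^{-\lambda_j^2/2\mu}\cosh(\lambda_jy)\,c_j(t)e_j(x).
\end{equation*}
For each $t$, the function $W_t$ is harmonic in $M\times\R$ and vanishes on $\partial M\times\R$. The function $v(x,t)=W_t(x,0)$ is a smooth solution of \eqref{E:wave}.

\begin{lemma}\label{L:1}
Let $N(u)=1$, $\Lambda=\Lambda(u)$ and $\mu\ge\Lambda$. Then
\begin{equation}\label{E:v}
\Lambda(v)\le\Lambda\quad\text{and}\quad N(v)\ge e^{-2\Lambda}.
\end{equation}
Moreover, there are $k=k(n)$ and $C=C(M,T)$ such that for $t\in[0,T]$, $|y|\le 1$, $0<\e\le1$ and $x\in M$,
\begin{align}
|W_t(x,y)|+|\nabla_{x,y}W_t(x,y)|&\le C\mu^ke^{\mu y^2/2},\label{E:big}\\
|W_t(x,y)|&\le C(\mu/\e)^ke^{\mu y^2/2}\left(\|u(x,\cdot)\|_{L^2(t-\e,t+\e)}+e^{-\mu\e^2/16}\right).\label{E:small}
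\end{align}
When $x\in\partial M$, \eqref{E:small} also holds with $\dn W_t$ and $\dn u$ in place of $W_t$ and $u$.
\end{lemma}

\begin{proof}
Passing from $u$ to $v$ multiplies $w_j$ by $e^{-\lambda_j^2/\mu}$, which decreases with $\lambda_j$. This cannot increase the weighted mean of $1+\lambda_j^2$, so $\Lambda(v)\le\Lambda$. By Jensen's inequality,
\begin{equation*}
N(v)\ge N_-(v)\ge e^{-\Lambda^2/2\mu}N_-(u)\ge\Lambda^{-1}e^{-\Lambda/2}\ge e^{-2\Lambda}.
\end{equation*}

Let $\psi(s)=\operatorname{Re}G(t+iy-s)$. Its derivatives of total order $i$ in $(s,y)$ are bounded by
\begin{equation*}
C_i\,\mu^{i+\frac12}(1+|s-t|)^ie^{\mu y^2/2}e^{-\mu(s-t)^2/2},
\end{equation*}
so \eqref{E:big} follows from \eqref{E:smooth}. Choose $\chi\in C_0^\infty(t-\e,t+\e)$ with $\chi=1$ for $|s-t|\le\e/2$ and $|\chi^{(i)}|\le C_i\e^{-i}$. Then $W_t(x,y)=u_{\chi\psi}(x)+u_{(1-\chi)\psi}(x)$. For the first term, use $\|\chi\psi\|_{L^2}\le C\mu^{1/4}e^{\mu y^2/2}$. For the second, use \eqref{E:smooth} and the inequality
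\begin{equation*}
e^{-\mu(s-t)^2/2}\le e^{-\mu\e^2/16}e^{-\mu(s-t)^2/4},\quad\text{when}\ |s-t|\ge\e/2.
\end{equation*}
This gives \eqref{E:small}. The argument for the normal derivative is the same.
\end{proof}

We need some local facts on harmonic functions $W$ in $M\times\R$ which vanish on $\partial M\times\R$. If $\partial M\neq\emptyset$, we double $M$ across its boundary using normal coordinates and extend $W$ as an odd function. In a fixed finite family of charts, $W$ then solves
\begin{equation}\label{E:div}
\nabla\cdot(\mathbf A\nabla W)=0,
\end{equation}
where $\mathbf A$ is symmetric, Lipschitz and uniformly elliptic. Thus interior estimates for \eqref{E:div} hold uniformly up to $\partial M$. For $z\in M$ we write
\begin{equation*}
Q(z,\rho)=B(z,\rho)\times(-\rho,\rho).
\end{equation*}
The $a$-dimensional content of a set is the infimum of $\sum\rho_i^a$ over its coverings by balls of radii $\rho_i$.

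The next statement is the propagation of smallness of Logunov and Malinnikova \cite[Theorems 2.1 and 5.1]{LM} for \eqref{E:div} in dimension $n+1$, after rescaling.

\smallskip
\emph{There are $\gamma=\gamma(n)\in(0,1)$ and constants $C_0\ge2$, $\rho_0>0$ depending on $M$ with the following property. Let $\rho\le\rho_0$, and let $\mathcal F\subset Q(z,\rho)$ have $(\sigma+1)$-dimensional content at least $c\rho^{\sigma+1}$. If $\sigma>n-1$, then}
\begin{equation}\label{E:LM}
\sup_{Q(z,\rho)}|W|\le C\Big(\sup_{\mathcal F}|W|\Big)^\theta\Big(\sup_{Q(z,C_0\rho)}|W|\Big)^{1-\theta},
\end{equation}
\emph{where $C$ and $\theta\in(0,1)$ depend only on $M$, $\sigma$ and $c$. If $\sigma=n-1-\gamma$, the same holds with $|\nabla W|$ in place of $|W|$.}
\smallskip

To apply it with an exponent $\theta$ that does not depend on $m$, we move to a ball where $\nu$ is as concentrated as possible.

\begin{lemma}\label{L:2}
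Let $\nu$ satisfy \eqref{E:nu} with $m\le\frac12$, and let $0<\sigma<s$ and $0<\delta\le 1$. There are $C=C(M,s,\sigma,\delta)$ and $c=c(\sigma)>0$ such that the following holds. For each $x\in M$ there are $z\in\supp\nu$ and $\rho\in[m^C,\delta]$, with $d(x,z)\le\ell+\delta$, such that for every Borel function $h\ge0$ there is a set $F\subset B(z,\rho)\cap\supp\nu$ on which
\begin{equation*}
h\le m^{-C}\int_Mh\,d\nu,
\end{equation*}
and for which $F\times(-\rho,\rho)$ has $(\sigma+1)$-dimensional content at least $c\rho^{\sigma+1}$.
\end{lemma}

\begin{proof}
Let $\nu_x$ be the restriction of $\nu$ to $B(x,\ell)$ and set
\begin{equation*}
D=\sup\{\rho^{-\sigma}\nu_x(B(z,\rho)):z\in\supp\nu,\ 0<\rho\le\delta\}.
\end{equation*}
The support of $\nu$ is covered by $C(M,\delta)$ balls of radius $\delta$ centered on it. Hence \eqref{E:nu} gives $m/C(M,\delta)\le D\le1$. Choose $z$ and $\rho$ with $\nu_x(B(z,\rho))\ge D\rho^\sigma/2$. This ball meets $B(x,\ell)$, so $d(x,z)\le\ell+\delta$. Also, $\rho^{s-\sigma}\ge D/2$. Since $m\le\frac12$, both $\rho$ and $\nu_x(B(z,\rho))$ are bounded below by a power of $m$.

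Let $F$ be the subset of $B(z,\rho)\cap\supp\nu$ where $h\le2\int h\,d\nu/\nu_x(B(z,\rho))$. By Chebyshev's inequality, $\nu_x(F)\ge D\rho^\sigma/4$. Cover $F\times(-\rho,\rho)$ by balls of radii $\rho_i$, each of which meets this set. If some $2\rho_i>\delta$, then $\sum\rho_i^{\sigma+1}\ge(\rho/2)^{\sigma+1}$. Otherwise the $i$-th ball projects into a ball of radius $2\rho_i$ centered on $\supp\nu$, so its $\nu_x\times dy$ measure is at most $D(2\rho_i)^{\sigma+1}$. Therefore
\begin{equation*}
D\sum(2\rho_i)^{\sigma+1}\ge2\rho\,\nu_x(F)\ge D\rho^{\sigma+1}/2,
\end{equation*}
and $D$ cancels.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:1}]
It is enough to prove \eqref{E:mainnu}. Indeed, \eqref{E:main} follows from it and the Cauchy--Schwarz inequality, with $s=n$ and $\nu$ a small multiple of $\chi_E\,dx$. Here and below, constant factors are absorbed into powers of $m$, because $m\le\frac12$ and $\Lambda(u)\ge1$.

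Assume that $N(u)=1$ and put
\begin{equation*}
\Lambda=\Lambda(u),\qquad h(x)=\|u(x,\cdot)\|_{L^2(0,T)},\qquad H=\int_Mh\,d\nu.
\end{equation*}
Fix $\sigma\in(n-1,\min\{s,n\})$, and let $\theta$ be the exponent in \eqref{E:LM} for this $\sigma$ and the constant $c$ of Lemma \ref{L:2}. Set $\e=\min\{1,(T-2\ell)/4\}$ and $I=[\e,T-\e]$. Choose $\delta>0$ with
\begin{equation}\label{E:delta}
\delta<\e,\qquad\delta\le\rho_0,\qquad C_0^2\delta^2\le\theta\e^2/32.
\end{equation}
Then $|I|>2(\ell+\delta)$. The centers $z$ given by Lemma \ref{L:2}, as $x$ runs over $M$, form an $(\ell+\delta)$-dense set $X$. The corresponding radii are all at least $r=m^C\le\frac12$.

Let $\mu\ge\Lambda$. Apply Theorem \ref{T:3} to $v$, with these $X$, $r$ and $I$, and use \eqref{E:v}. We obtain a time $t\in I$ and one of the balls $B(z,\rho)$ of Lemma \ref{L:2} such that
\begin{equation}\label{E:lower}
\sup_{Q(z,\rho)}|W_t|\ge m^{C_1\Lambda},
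\end{equation}
where $C_1$ does not depend on $\mu$, $m$, $\nu$ or $u$.

Let $F$ be the set that Lemma \ref{L:2} associates with this ball and $h$. By \eqref{E:big}, \eqref{E:small} and \eqref{E:delta},
\begin{align*}
\sup_{Q(z,C_0\rho)}|W_t|&\le C\mu^ke^{\theta\mu\e^2/64}\le Ce^{\theta\mu\e^2/32},\\
\sup_{F\times(-\rho,\rho)}|W_t|&\le Ce^{\theta\mu\e^2/32}\left(m^{-C}H+e^{-\mu\e^2/16}\right).
\end{align*}
These bounds, \eqref{E:LM} and \eqref{E:lower} give
\begin{equation}\label{E:last}
m^{C_1\Lambda}\le Ce^{\theta\mu\e^2/32}\left(m^{-C}H\right)^\theta+Ce^{-\theta\mu\e^2/32}.
\end{equation}
Take $\mu=b\Lambda\log(1/m)$, where $b=b(M,\ell,T,s)\ge2$ is so large that the last term is at most half of the left-hand side. Then \eqref{E:last} yields $H\ge m^{C\Lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:2}]
Again it suffices to treat measures, since a small multiple of the surface measure on $\Gamma$ satisfies \eqref{E:nu} with $s=n-1$. Take $\sigma=n-1-\gamma$ and $h(x)=\|\dn u(x,\cdot)\|_{L^2(0,T)}$, and let $\theta$ be the exponent in the gradient version of \eqref{E:LM}. Choose $\e$, $\delta$ and $X$ as before, so that \eqref{E:lower} holds. Now $z\in\partial M$ and $W_t(z,y)=0$ for all $y$. Integration along curves issuing from $z$ gives
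\begin{equation*}
m^{C_1\Lambda}\le\sup_{Q(z,\rho)}|W_t|\le\sup_{Q(z,\rho)}|\nabla W_t|.
\end{equation*}
The set $F\times(-\rho,\rho)$ lies in $\partial M\times\R$, where $|\nabla W_t|=|\dn W_t|$. By Lemma \ref{L:1}, the two upper bounds preceding \eqref{E:last} therefore hold for $|\nabla W_t|$. The gradient version of \eqref{E:LM} gives \eqref{E:last}, and the same choice of $\mu$ completes the proof.
\end{proof}

\begin{remark}\label{R:1}
Let $E$ be as in Theorem \ref{T:1}. Distinguishing the cases $\Lambda(u)\ge1/\eta$ and $\Lambda(u)<1/\eta$, we obtain
\begin{equation}\label{E:eta}
N_-(u)\le m^{-C/\eta}\|u\|_{L^2(E\times(0,T))}+\eta N(u),\quad\text{for}\ 0<\eta\le1.
\end{equation}
This is \eqref{E:LL} for measurable sets, with $\kappa=C\log(1/m)$. Taking logarithms in \eqref{E:main} also gives the stability estimate
\begin{equation*}
N_-(u)\le\frac{C\log(1/m)\,N(u)}{\log\left(2+N(u)/\|u\|_{L^2(E\times(0,T))}\right)}.
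\end{equation*}

As in \cite{R,LL}, \eqref{E:eta} bounds the cost of approximate control. \emph{Given $(p_0,p_1)$ of norm one in $H^1_0\times L^2$ and $0<\eta\le1$, there is $f$ with $\|f\|_{L^2(E\times(0,T))}\le m^{-C/\eta}$ such that the Dirichlet solution of $\partial_t^2p-\triangle p=f\chi_E$ with data $(p_0,p_1)$ satisfies}
\begin{equation*}
\|(p,\partial_tp)(T)\|_{L^2\times H^{-1}}\le\eta.
\end{equation*}

To see this, note that the functional $J(u)=\langle p_1,u_0\rangle-\langle p_0,u_1\rangle$ is bounded by $N_-(u)$. By \eqref{E:eta} and the energy estimate, after changing $C$,
\begin{equation*}
|J(u)|\le m^{-C/\eta}\|u\|_{L^2(E\times(0,T))}+\eta\|(u,\partial_tu)(T)\|_{H^1\times L^2}.
\end{equation*}
The Hahn--Banach theorem then gives $f$ of the required size and $(q_0,q_1)$ of norm at most $\eta$ in $L^2\times H^{-1}$ such that, for all $u$,
\begin{equation*}
J(u)+\int_0^T\!\!\int_Efu\,dx\,dt=\langle q_1,u(T)\rangle-\langle q_0,\partial_tu(T)\rangle.
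\end{equation*}
By Green's formula, the left-hand side equals $\langle\partial_tp(T),u(T)\rangle-\langle p(T),\partial_tu(T)\rangle$. Hence $(p,\partial_tp)(T)=(q_0,q_1)$.
\end{remark}

\begin{remark}\label{R:2}
The time, the rate and the dimension in Theorem \ref{T:1} are optimal.

If $d(x,E_*)>T/2$ for some $x$, a solution whose data at time $T/2$ are supported close to $x$ vanishes almost everywhere on $E\times(0,T)$, by finite speed of propagation.

On the sphere $S^2$, let $u=\cos(\sqrt{j(j+1)}\,t)\operatorname{Re}(x_1+ix_2)^j$, and let $E$ be the cap of area $m$ centered at $(0,0,1)$. Then $\Lambda(u)$ is comparable to $j$ and $|u|\le(Cm)^{j/2}$ on $E\times\R$, while $N(u)$ is bounded below. So \eqref{E:main} cannot be improved, in $m$ or in $\Lambda(u)$, except for the value of $C$.

The solutions on $S^n$ that are odd in one coordinate vanish on an equator at all times. Thus \eqref{E:mainnu} fails for $s=n-1$.

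Finally, $E\times(0,T)$ cannot be replaced by an arbitrary space-time set of positive measure. On a flat torus, $u=\varphi(x_1-t)$ vanishes on most of space-time when $\varphi$ has small support. We do not know whether uniqueness holds, even locally, from products $E\times F$ with $F\subset\R$ merely measurable. Nor do we claim that the range of $s$ in Theorem \ref{T:2} is optimal.
\end{remark}

\section{Proof of Theorem \ref{T:3}}\label{S:3}

We use two lemmas. The first is a three-ball inequality whose exponent is asymptotically the Euclidean one. Let $W\not\equiv0$ be harmonic in $M\times\R$ and vanish on $\partial M\times\R$. Fix $z\in M$ and write $S(\rho)=\sup_{Q(z,\rho)}|W|$.

\begin{lemma}\label{L:3}
There are $C$ and $L_*$, depending only on $M$, such that the following holds. For $L\ge L_*$, $r=e^{-L}$ and $R=L^{-2}$, there is $q$ with $0<q\le1+CL^{-1}\log L$ and
\begin{equation*}
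S(2r)^{1+q}\le C\,S(r^2)\,S(R)^q.
\end{equation*}
\end{lemma}

\begin{proof}
We recall the monotonicity formula of Garofalo and Lin \cite{GL} for \eqref{E:div}. In suitable coordinates centered at $(z,0)$ there are a weighted mean $\mathcal H(\rho)$ of $W^2$ over the sphere of radius $\rho$, with weight comparable to one, and a frequency function $\beta(\rho)\ge0$. For $\rho$ below a fixed radius,
\begin{equation*}
(\log\mathcal H)'(\rho)=2\beta(\rho)/\rho+O(1)\quad\text{and}\quad e^{C\rho}\beta(\rho)\ \text{is nondecreasing}.
\end{equation*}
Let $\Theta$ be a positive solution of $(\log\Theta)'=\beta/\rho$ which is comparable to $\mathcal H^{1/2}$. Since $\Theta$ is nondecreasing, local boundedness for \eqref{E:div} gives a constant $C_2=C_2(M)\ge2$ with
\begin{equation}\label{E:Theta}
C_2^{-1}S(\rho/C_2)\le\Theta(\rho)\le C_2S(C_2\rho).
\end{equation}

Put $\rho_1=r^2/C_2$, $\rho_2=2C_2r$ and $\rho_3=R/C_2$. These radii are increasing when $L$ is large. If $\rho\le\rho_2\le\rho'\le\rho_3$, then $\beta(\rho)\le e^{CR}\beta(\rho')$. Integration gives
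\begin{equation*}
\log\frac{\Theta(\rho_2)}{\Theta(\rho_1)}\le q\log\frac{\Theta(\rho_3)}{\Theta(\rho_2)},\qquad q=e^{CR}\,\frac{L+\log(2C_2^2)}{L-2\log L-\log(2C_2^2)}.
\end{equation*}
Thus $\Theta(\rho_2)^{1+q}\le\Theta(\rho_1)\Theta(\rho_3)^q$, and the lemma follows from \eqref{E:Theta}.
\end{proof}

The second lemma is the inductive step. Given $r>0$, $K\ge1$ and a closed interval $J$, let $\mathcal P(r,J,K)$ be the assertion that
\begin{equation*}
\sup_{X_r\times J}\left(|u|+r|\nabla_xu|\right)\ge r^{K\Lambda(u)}N(u)
\end{equation*}
for all smooth solutions $u$ and all $\ell$-dense sets $X$.

\begin{lemma}\label{L:4}
There are $C_3$ and $L_{**}$, depending only on $M$ and $T$, with the following property. Let $L\ge L_{**}$, $r=e^{-L}$ and $J'=J+[-\frac1L,\frac1L]\subset[0,T]$. If $\mathcal P(r,J,K)$ holds, then for all smooth solutions $u$ and all $\ell$-dense sets $X$,
\begin{equation}\label{E:step}
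\sup_{X_{r^2}\times J'}|u|\ge(r^2)^{K'\Lambda(u)}N(u),\qquad K'=K\left(1+C_3\frac{\log L}{L}\right).
\end{equation}
In particular, $\mathcal P(r^2,J',K')$ holds.
\end{lemma}

\begin{proof}
Assume that $N(u)=1$. Put $\Lambda=\Lambda(u)$, $A=K\Lambda\ge1$ and
\begin{equation*}
\e=L^{-1},\qquad R=L^{-2},\qquad\mu=64AL^3.
\end{equation*}
In this proof, $C$ depends only on $M$ and $T$; it does not depend on $K$. For large $L$ we have
\begin{equation}\label{E:par}
\mu\ge\Lambda,\qquad\mu\e^2/16=4AL,\qquad\mu R^2/2\le A,\qquad\log(\mu/\e)\le CA\log L.
\end{equation}

Apply $\mathcal P(r,J,K)$ to $v$. By \eqref{E:v}, there are $z\in X$ and $t\in J$ such that
\begin{equation*}
\sup_{B(z,r)}\left(|v(t)|+r|\nabla_xv(t)|\right)\ge\tfrac12r^Ae^{-2\Lambda}.
\end{equation*}
Let $S(\rho)=\sup_{Q(z,\rho)}|W_t|$. The interior gradient estimate for \eqref{E:div} bounds the left-hand side by $CS(2r)$. Hence
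\begin{equation*}
\log S(2r)\ge-A(L+C).
\end{equation*}
On the other hand, \eqref{E:big} and \eqref{E:par} give $\log S(R)\le CA\log L$. By Lemma \ref{L:3},
\begin{equation}\label{E:r2}
\log S(r^2)\ge-(1+q)A(L+C)-CA\log L\ge-2AL-CA\log L.
\end{equation}

Since $(t-\e,t+\e)\subset J'$, \eqref{E:small} and \eqref{E:par} show that
\begin{equation*}
S(r^2)\le e^{CA\log L}\Big(\sup_{X_{r^2}\times J'}|u|+e^{-4AL}\Big).
\end{equation*}
When $L$ is larger than a constant depending only on $M$ and $T$, the contribution of $e^{-4AL}$ is at most half of the lower bound in \eqref{E:r2}. Therefore
\begin{equation*}
\sup_{X_{r^2}\times J'}|u|\ge\exp(-2AL-CA\log L),
\end{equation*}
which is \eqref{E:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:3}]
Choose $L_0\ge\max\{L_{**},3\}$ with $|I|-4/L_0>2\ell$. Set $L_j=2^jL_0$ and $r_j=e^{-L_j}$. Let $J_0$ be the interval obtained by removing a length $2/L_0$ from each end of $I$, and let
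\begin{equation*}
J_{j+1}=J_j+[-1/L_j,1/L_j].
\end{equation*}
Then $r_{j+1}=r_j^2$, and all the intervals $J_j$ are contained in $I$.

We first check that $\mathcal P(r_0,J_0,K_0)$ holds for some $K_0\ge1$. Fix a finite $r_0/4$-dense set $Z\subset M$. Given an $\ell$-dense set $X$, let $\omega$ be the union of the balls $B(z,r_0/2)$, $z\in Z$, which meet $X$. Then $X\subset\omega\subset X_{r_0}$, so $2\max_xd(x,\omega)\le2\ell<|J_0|$. Only finitely many sets $\omega$ can arise, and \eqref{E:LL} holds for all of them with the same constants. We may use it on $J_0$, because a time translation of length at most $T$ changes $N$ and $N_-$ by bounded factors. Taking $\mu=\mu_0+2C\Lambda(u)$ absorbs the last term in \eqref{E:LL} and gives
\begin{equation*}
N(u)=\Lambda(u)N_-(u)\le e^{C\Lambda(u)}\|u\|_{L^2(J_0;H^1(\omega))}.
\end{equation*}
Since $r_0<1$ is fixed, this implies $\mathcal P(r_0,J_0,K_0)$ when $K_0$ is large.

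The threshold $L_{**}$ does not depend on $K_0$, so Lemma \ref{L:4} can be applied for $j=0,1,2,\dots$ It gives
\begin{equation*}
\sup_{X_{r_j}\times I}|u|\ge r_j^{K_\infty\Lambda(u)}N(u),\quad j\ge1,\qquad K_\infty=K_0\prod_{i\ge0}\left(1+C_3\frac{\log L_i}{L_i}\right).
\end{equation*}
The product converges because $L_i=2^iL_0$. Given $0<r\le\frac12$, let $j\ge1$ be the first index with $r_j\le r$. If $j\ge2$, then $r_j=r_{j-1}^2\ge r^2$. If $j=1$, then $r_j=e^{-2L_0}\ge r^{3L_0}$. In both cases $X_{r_j}\subset X_r$, and the theorem holds with $K=3L_0K_\infty$.
\end{proof}

\end{document}
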